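\documentclass[12pt]{article}
\usepackage{a4,amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}{Claim}
\newtheorem{conjecture}{Conjecture}
\newtheorem{problem}[conjecture]{Problem}
\def\FF{{\cal F}}
\def\HH{{\cal H}}
\def\EE{{\cal E}}
\def\ZZ{{\mathbb Z}}
\def\RR{{\mathbb R}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}
\title{Finiteness and decidability in multigraph Tur\'an problems}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Brown, Erd\H{o}s and Simonovits established three properties of Tur\'an problems for multigraphs with edge multiplicity at most two. Each problem is solved asymptotically by blow-ups of a finite pattern, the Tur\'an densities are well-ordered, and the density of a finite family can be computed exactly. We determine for which bounds $q$ on the multiplicity each property holds. The first holds if and only if $q\le 4$; for $q=5$, a finite family can have irrational density. The second holds for $q=3$, the case of the jumping constant conjecture left open by R\"odl and Sidorenko. The third holds if and only if $q\le 3$. The negative results resemble constructions of finitely forcible graphons, with constraints given by forbidden subgraphs.
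\end{abstract}

\section{Introduction}

The Erd\H{o}s--Stone--Simonovits theorem~\cite{ESi,ESt} solves every Tur\'an problem for graphs up to an error of $o(n^2)$: a complete multipartite graph is asymptotically extremal. This paper is about the extent to which the theorem survives when parallel edges are allowed. A {\em $q$-multigraph} is a loopless multigraph with all multiplicities at most $q$. The {\em Tur\'an density} of a family $\FF$ of $q$-multigraphs is
\[\pi(\FF)=\lim_{n\to\infty}{\rm ex}(n,\FF)\Big/\binom n2,\]
where ${\rm ex}(n,\FF)$ is the largest number of edges of an $n$-vertex $q$-multigraph containing no member of $\FF$. The role of complete multipartite graphs is played by blow-ups of finite symmetric matrices, which we call patterns. A pattern is {\em extremal} for $\FF$ if its blow-ups avoid $\FF$ and their densities approach $\pi(\FF)$; see Section~\ref{sec:notation} for details.

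Brown, Erd\H{o}s and Simonovits~\cite{BES73,BES78,BES85} developed a complete theory for $q=2$. Every family has an extremal pattern, and so its density is rational. There is no infinite decreasing sequence of densities. Finally, an algorithm finds the extremal patterns of a finite family. Sidorenko~\cite{Sid} later gave another approach to these results. Their extension to larger $q$ is the subject of the following conjectures and problem, which we state in our notation; see the survey~\cite{BS02} for the history.

\begin{conjecture}[Brown, Erd\H{o}s and Simonovits]\label{conj:pattern}
Every family of $q$-multigraphs has an extremal pattern.
\end{conjecture}

\begin{conjecture}[Jumping constant conjecture]\label{conj:jump}
The set of Tur\'an densities of families of $q$-multigraphs is well-ordered.
\end{conjecture}

\begin{problem}\label{prob:alg}
Is there an algorithm that determines the Tur\'an density of a finite family of $q$-multigraphs?
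\end{problem}

R\"odl and Sidorenko~\cite{RS} disproved Conjecture~\ref{conj:jump} for $q\ge4$. For $q=3$, Horn, La Fleur and R\"odl~\cite{HLR} proved it for densities smaller than two and left the interval $[2,3)$ open. To the best of our knowledge, Conjecture~\ref{conj:pattern} and Problem~\ref{prob:alg} have been open for all $q\ge 3$. We settle all three for every $q$.

\begin{theorem}\label{thm:pattern}
If $q\le4$, then every family of $q$-multigraphs has an extremal pattern. If $q\ge5$, then some finite family of $q$-multigraphs has Tur\'an density $(73-\sqrt5)/22$ and no extremal pattern.
\end{theorem}

\begin{theorem}\label{thm:jump}
The set of Tur\'an densities of families of $3$-multigraphs is well-ordered.
\end{theorem}

\begin{theorem}\label{thm:alg}
If $q\le3$, then an algorithm computes the rational number $\pi(\FF)$ for every finite family $\FF$ of $q$-multigraphs. If $q\ge4$, then it is undecidable whether such a family satisfies $\pi(\FF)=3$.
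\end{theorem}

Negative results of this kind are known when the objective has degree at least three. Finite families of $3$-uniform hypergraphs can have irrational densities~\cite{BT,Pik}, Li and Liu~\cite{LL} recently proved that hypergraph Tur\'an problems are undecidable, and Hatami and Norine~\cite{HN} proved the same for linear inequalities between subgraph densities. For multigraphs, the objective is only a quadratic form.

Our constructions resemble the approach that Glebov, Kr\'al' and Volec~\cite{GKV} introduced to build a finitely forcible graphon with a non-compact space of typical vertices. There are two points of contact. First, in both settings finitely many local constraints and one extremal density can force an infinite sequence of parts of geometrically decreasing sizes. Second, like them, we describe a complicated structure by constraints on decorated vertices, which are then translated into ordinary constraints. The translation in~\cite{GKV} uses polynomial identities between densities. We can only forbid subgraphs, so no required edge can be guaranteed to exist, and we have to show that omitting edges never pays off.

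The positive results use the negative definiteness of minimal optimal matrices~\cite{Sid}, Hoffman's idea of replacing a large clique with a single limit vertex~\cite{Hof}, and the root system method of Cameron, Goethals, Seidel and Shult~\cite{CGSS}.

\section{Notation}\label{sec:notation}

A {\em pattern} is a finite symmetric matrix with entries in $\{0,\ldots,q\}$; its indices are called vertices. We identify a $q$-multigraph with its adjacency matrix, which is a pattern with zero diagonal, and do the same for graphs. A multigraph $G$ {\em contains} $F$ if there is an injection $\varphi$ with $F(u,v)\le G(\varphi(u),\varphi(v))$ for all $u,v$. Forbidden multigraphs are assumed to have at least one edge. A multigraph is {\em complete} if any two distinct vertices are adjacent. An {\em $a$-clique} is a set of vertices in which all pairs have multiplicity exactly $a$. The all-one matrix is denoted by $J$.

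A {\em blow-up} of a pattern $A$ replaces each vertex $i$ with a class of vertices, and joins distinct vertices from the classes $i$ and $j$ by $A(i,j)$ edges. The {\em Lagrangian} $\lambda(A)$ is the maximum of $x^TAx$ over probability vectors $x$. The pattern $A$ is {\em admissible} for $\FF$ if none of its blow-ups contains a member of $\FF$. In that case $\lambda(A)\le\pi(\FF)$, and $A$ is extremal if equality holds. A pattern is {\em dense} if all its proper non-empty principal submatrices have smaller Lagrangians.

Forbidding an edge of multiplicity $q+1$ turns a problem for $q$-multigraphs into an equivalent problem for any larger multiplicity. It therefore suffices to prove each positive result for the largest claimed $q$ and each negative result for the smallest.

We use two published results on quadratic forms. The first is due to Witt, see~\cite[Chapter 4]{CS}. The second is due to Vijayakumar~\cite{Vij}, see also~\cite{JP}.

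\begin{theorem}\label{thm:witt}
A positive definite integral lattice generated by vectors of squared length one or two is an orthogonal sum of a lattice $\ZZ^m$ and root lattices of the types $A_n$, $D_n$, $E_6$, $E_7$ and $E_8$.
\end{theorem}

\begin{theorem}\label{thm:vij}
There is a constant $m_0\ge2$ with the following property. A symmetric matrix with diagonal entries $2$ and other entries in $\{-1,0,1\}$ is positive semidefinite whenever all its principal submatrices of order at most $m_0$ are.
\end{theorem}

\section{Dense multigraphs}

The lemmas in this section are known~\cite{BS84,Sid}. We include their short proofs.

\begin{lemma}\label{lm:dense}
Let $A$ be a dense pattern. Then $y^TAy<0$ for every non-zero vector $y$ with zero sum, the matrix $\lambda(A)J-A$ is positive semidefinite, and $\lambda(A)$ is rational. Every dense multigraph is complete.
\end{lemma}

\begin{proof}
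An optimal vector $x$ is positive. Hence $Ax=\lambda(A){\bf 1}$, and $y^TAy\le0$ whenever $y$ has zero sum. If equality held for some $y\ne0$, then moving from $x$ along $y$ would give an optimal vector with a zero entry. Writing an arbitrary vector as $tx+y$ proves the second assertion. The first assertion implies that the linear system $Ax=\lambda{\bf 1}$, ${\bf 1}^Tx=1$ has a unique solution $(x,\lambda)$, which must be rational. For the last assertion, take $y=e_u-e_v$.
\end{proof}

In particular, the Lagrangian of any pattern is rational, and it can be computed by solving this system for all principal submatrices.

\begin{lemma}\label{lm:sample}
For every $m$, every multigraph $G$ has an induced submultigraph with at most $m$ vertices and Lagrangian at least $(1-1/m)\lambda(G)$.
\end{lemma}

\begin{proof}
Sample $m$ vertices independently according to an optimal vector. If $x$ is their empirical distribution, then the expectation of $x^TGx$ is $(1-1/m)\lambda(G)$.
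\end{proof}

\begin{lemma}\label{lm:sup}
The density $\pi(\FF)$ is the supremum of $\lambda(G)$ over dense multigraphs $G$ that are admissible for $\FF$.
\end{lemma}

\begin{proof}
Fix $m\ge2$, and consider $n$-vertex multigraphs that avoid $\FF$ and have ${\rm ex}(n,\FF)$ edges. By averaging, some $m$-vertex multigraph $G$ with at least $(\pi(\FF)-1/m)\binom m2$ edges has $\Omega(n^m)$ copies in infinitely many of them. An $m$-uniform hypergraph with $\Omega(n^m)$ edges contains arbitrarily large complete $m$-partite subhypergraphs as $n\to\infty$~\cite{Erd}. We apply this to the copies of $G$ that respect a random partition into $m$ parts, and conclude that $G$ is admissible. We have $\lambda(G)\ge(1-1/m)(\pi(\FF)-1/m)$, and a minimal induced submultigraph of $G$ with the same Lagrangian is dense.
\end{proof}

\section{The fan multigraph}

This section proves the second part of Theorem~\ref{thm:pattern}. The {\em fan multigraph} $M$ has vertices $z,v_1,v_2,\ldots$ and multiplicities
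\[M(z,v_1)=5,\qquad M(z,v_{i+1})=M(v_i,v_{i+1})=4\quad\mbox{for }i\ge1.\]
All other pairs have multiplicity $3$. Let $\FF_M$ consist of the complete $5$-multigraphs with at most ten vertices that are not contained in $M$. Set $\theta=(3-\sqrt5)/2$, so that $\theta+1/\theta=3$.

\begin{proposition}\label{prop:fan}
It holds that $\pi(\FF_M)=3+\frac1{5-\theta}=\frac{73-\sqrt5}{22}$.
\end{proposition}

\begin{proof}
Let $G$ be dense and admissible. Since $G$ is complete, any ten of its vertices induce a multigraph contained in $M$. Call a pair {\em heavy} if its multiplicity is at least four. Suppose first that no pair has multiplicity five and the graph $B$ of heavy pairs has maximum degree at most three. Then $x^TGx\le3+x^T(B-3I)x\le3$ for every probability vector $x$.

Otherwise, we claim that $G$ has a vertex $z'$ with the following properties. The graph $B$ of heavy pairs of $G-z'$ has maximum degree at most two. There is at most one pair of multiplicity five, and such a pair joins $z'$ to a vertex $v$ of degree at most one in $B$.

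If some vertex has four heavy neighbors, let it be $z'$. Every embedding of these five vertices in $M$ sends $z'$ to $z$, and a failure of the properties would be witnessed by at most four more vertices. So $z'$ is as required. In the remaining case, $G$ has a pair of multiplicity five. If neither of its ends could serve as $z'$, then the pair and the two witnesses would form a set of at most ten vertices with no embedding in $M$. This proves the claim.

Let $x$ be a probability vector, let $s=x_{z'}$, and let $y$ be the rest of $x$. Since $8s(1-s)+3(1-s)^2=3+2s-5s^2$, we have
\begin{equation}\label{eq:fan}
x^TGx\le 3+2s-5s^2+2sy_v-y^T(3I-B)y,
\end{equation}
where the term $2sy_v$ is omitted if $v$ does not exist. Each component of $B$ contributes a non-negative amount to $y^T(3I-B)y$. The component of $v$ is a path starting at $v$. If $y_1,\ldots,y_n$ are the entries along this path and $y_0=s$, then
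\begin{equation}\label{eq:squares}
2\sum_{i=1}^ny_{i-1}y_i-3\sum_{i=1}^ny_i^2=\theta s^2-\theta y_n^2-\frac1\theta\sum_{i=1}^n(y_i-\theta y_{i-1})^2.
\end{equation}
Hence $x^TGx\le3+2s-(5-\theta)s^2\le3+1/(5-\theta)$, and Lemma~\ref{lm:sup} gives the upper bound.

A complete multigraph in a blow-up of a multigraph uses each class at most once. So every finite submultigraph of $M$ is admissible. Give $z$ the weight $s=1/(5-\theta)$ and $v_i$ the weight $\theta^is$ for $i\le n$. These weights sum to less than $s/(1-\theta)<1$. Spread the remaining weight evenly over $v_{n+2},v_{n+4},\ldots,v_{3n}$. Then \eqref{eq:fan} is an equality, and \eqref{eq:squares} shows that the value is $3+1/(5-\theta)-O(1/n)$.
\end{proof}

Since Lagrangians of patterns are rational, $\FF_M$ has no extremal pattern.

\section{Constraints}

This section and the next prove the second part of Theorem~\ref{thm:alg}. As in~\cite{RS}, we perturb a $3$-clique by a sparse graph. For a graph $H$, let $H^+$ be the $4$-multigraph in which the edges of $H$ have multiplicity four and the other pairs have multiplicity one.

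\begin{lemma}\label{lm:spectral}
Let $\HH$ be a family of graphs, each with an edge, and let $\HH^+=\{H^+:H\in\HH\}$. Then $\pi(\HH^+)\ge3$. The inequality is strict if and only if some finite graph with no subgraph from $\HH$ has an eigenvalue larger than three.
\end{lemma}

\begin{proof}
The pattern with the single entry $3$ is admissible. Let $G$ be dense and admissible, and let $B$ be the graph of its pairs of multiplicity four. Since $G$ is complete, $B$ avoids $\HH$, and $x^TGx\le3+x^T(B-3I)x$. Conversely, if $B$ avoids $\HH$, then $3(J-I)+B$ is admissible. If the largest eigenvalue of $B$ exceeds three, then a non-negative eigenvector shows that this multigraph has Lagrangian larger than three.
\end{proof}

Fix a Turing machine with a one-way infinite tape, started on the empty tape. We may assume that it makes at least one step and can halt only with its head in the first position. Its configuration at time $t\ge0$ is a word $u^t$ of length $t+1$ over a finite alphabet. There is a function $f$ such that $u^{t+1}_i=f(u^t_{i-1},u^t_i,u^t_{i+1})$, where positions outside $u^t$ are read as a special symbol $\#$. The machine halts if and only if some $u^t$ starts with a {\em halting} symbol.

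There are six {\em port names}: left, right, up, down$_1$, down$_2$ and entry. A {\em decoration} consists of a symbol and a set of port names, which are called {\em active}. The {\em initial} decoration has the symbol $u^0$ and the active names entry, down$_1$ and down$_2$.

We represent decorations by ordinary graphs. A {\em cap} is $K_4$ with one edge subdivided, and a {\em diamond} is $K_4$ with one edge deleted. To {\em attach} one of them to a vertex, we join that vertex to a vertex of degree two in a new copy. The {\em gadget} of a decoration has a {\em central cycle} of length at least $30$, with different lengths for different decorations. We attach diamonds at the positions $0,1,3,6,10,15$ of the cycle and caps at all other positions. The six remaining vertices of degree two are the {\em ports}, named in the order above.

A {\em cell} of a graph is a subgraph isomorphic to a gadget. A vertex is {\em plain} if it lies on no cycle of length at most four.

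\begin{lemma}\label{lm:cells}
Suppose that all vertices of all cells of a graph have degree at most three. Then the central cycle of each cell is a component of the subgraph induced by the plain vertices. A cell, with its decoration and port names, is determined by any one of its central vertices, and also by any one of its ports.
\end{lemma}

\begin{proof}
Only the ports of a cell can be incident with further edges. Hence its central vertices are plain and its other vertices are not, which gives the first assertion. The central cycle determines the attached caps and diamonds, and its length determines the decoration. The gaps between consecutive diamonds are distinct, so the port names are determined. Finally, a port lies in a unique triangle, which determines its diamond and thereby a central vertex.
\end{proof}

Two active ports are {\em linked} if they are adjacent. The {\em right neighbor} of a cell $c$ is the cell whose left port is linked to the right port of $c$, and left neighbors are defined symmetrically. The {\em $j$-th child} of $c$ is the cell whose up port is linked to the port down$_j$ of $c$. Under the assumption of Lemma~\ref{lm:cells}, each port is linked to at most one port, and these cells are unique if they exist.

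Let $R$ be ten times the largest order of a gadget. Set
\[D=2\cdot4^{2R+1}\qquad\mbox{and}\qquad C=5(2R+1)D,\]
and choose $h>R$ with $2^h\ge6C$. A {\em root} is a vertex of degree four. A vertex or a cell is {\em sound} if all vertices within distance $R$ of it have degree three. We impose three groups of constraints on a graph.

\begin{description}
\item[Group 1: Root constraints.] The maximum degree is at most four. No root is within distance $R$ of a cell or within distance $2h$ of another root. The vertices within distance $h$ of any given root induce a tree.
\item[Group 2: Entry constraints.] Every sound vertex at distance exactly $h$ from a root is adjacent to the entry port of a cell with the initial decoration, and lies outside the diamond of that port.
\item[Group 3: Computation constraints.] Every sound cell $c$ satisfies the following.
\begin{itemize}
\item[(a)] If the left, right or down$_j$ port of $c$ is active, then $c$ has a left neighbor, a right neighbor or a $j$-th child, respectively.
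\item[(b)] Both down ports of $c$ are active if its left port is inactive and its symbol is not halting. They are also active if $c$ has a left neighbor with both down ports active.
\item[(c)] Suppose that $c$ has a $j$-th child $c'$. Let $\sigma^-$, $\sigma$ and $\sigma^+$ be the symbols of the left neighbor of $c$, of $c$, and of its right neighbor, with $\#$ for a missing neighbor. Then $c'$ has the symbol $f(\sigma^-,\sigma,\sigma^+)$, its left port is inactive if that of $c$ is, and it has a right neighbor $c''$. If $c$ has a right neighbor, then $c''$ is the $j$-th child of that neighbor. Otherwise, $c''$ has the symbol $f(\sigma,\#,\#)$ and its right port is inactive.
\end{itemize}
\end{description}

Group 1 implies the assumption of Lemma~\ref{lm:cells}. If a graph of maximum degree at most four violates a constraint, then so does the subgraph induced by a ball of radius $10h$ around the violation. Let $\HH$ consist of all graphs with at most $4^{10h+1}$ vertices that violate a constraint; note that $K_{1,5}\in\HH$. This finite family is computable from the machine, and every graph with no subgraph from $\HH$ satisfies all the constraints.

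\section{Forcing}

We show that a finite graph avoiding $\HH$ can have an eigenvalue larger than three exactly when the machine halts. The argument is divided into four claims.

\begin{claim}\label{cl:halt}
If the machine halts, then some finite graph avoids $\HH$ and has average degree larger than three.
\end{claim}

\begin{proof}
Suppose that it halts at time $T$. For each $t\le T$ and $\omega\in\{1,2\}^t$, take $t+1$ gadgets whose symbols spell $u^t$, and link them from left to right. For $t<T$, link the port down$_j$ of the $i$-th gadget of $\omega$ to the up port of the $i$-th gadget of $\omega j$. Choose the decorations so that the active ports are the linked ones and the entry port of the gadget with $t=0$. Attach a cap to each inactive port.

Next, take a tree of depth $h$ whose root has degree four and whose other inner vertices have degree three. Join each leaf to the active entry ports of two new copies of the graph just described. In the resulting graph $B^*$, one vertex has degree four and all others have degree three.

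We check that every subgraph $B$ of $B^*$ satisfies the constraints. The root lies on no cycle, so it lies in no cell. By Lemma~\ref{lm:cells}, the only cells of $B^*$ are the gadgets used to build it. Hence Group 1 holds in $B^*$, and so in $B$. Consider a cell of $B$, or a vertex at distance $h$ from the root in $B$; such a vertex is a leaf of the tree. If it is sound in $B$, then its neighborhood of radius $R$ is the same in $B$ as in $B^*$. So Groups 2 and 3 hold in $B$.
\end{proof}

For the rest of this section, assume that the machine does not halt, and let $B$ be a finite graph satisfying the constraints. Let $L$ be the set of vertices at distance exactly $h$ from a root. A {\em row of age $t$} is a sequence of cells spelling $u^t$ in which each cell is followed by its right neighbor, the left port of the first cell is inactive, and the right port of the last cell is inactive.

\begin{claim}\label{cl:rows}
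Each sound vertex $v\in L$ can be assigned a finite rooted tree of rows with the following properties. The top row is a single cell adjacent to $v$, and the rows at depth $t$ have age $t$. A row with an unsound cell is a leaf. Every other row has two successors, which start with the two children of its first cell. No cell occurs twice in all these trees together.
\end{claim}

\begin{proof}
Group 2 provides the top row. Suppose that all cells of a row of age $t$ are sound. Its first symbol is not halting, so all its cells have both children by (a) and (b). By (c), their $j$-th children and one more cell form a row of age $t+1$. This defines the trees.

The place of a cell in the trees can be recovered from the cell. Its left and right links determine its row and its position there, and the length of the row determines the age $t$. Following up links $t$ times from the first cell of the row reveals which successors were taken, and leads to the top cell. The entry port of that cell determines $v$. Hence no cell occurs twice, and the trees are finite because $B$ is.
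\end{proof}

Fix a real vector $x$ indexed by the vertices of $B$, and set
\[\EE=\sum_{uv\in E(B)}(x_u-x_v)^2+\sum_{\deg v\le2}x_v^2.\]
The next two claims use the random path method for bounding effective resistance, see~\cite{LP}.

\begin{claim}\label{cl:leaves}
It holds that $\sum_{v\in L}x_v^2\le C\EE$.
\end{claim}

\begin{proof}
For each cell $c$, fix one of its central vertices and let $x_c$ be the entry of $x$ there. For a cell or a vertex $c$, let $\EE_c$ be the sum of the terms of $\EE$ that involve only vertices within distance $R$ of $c$. Set $\eta_c=\sqrt{(2R+1)\EE_c}$.

Let $c$ be a cell or a vertex of $L$. The Cauchy--Schwarz inequality along a path of length at most $2R$ gives $|x_c-x_{c'}|\le\eta_c$ for every cell $c'$ joined to $c$ by an edge. If $c$ is unsound, then by Group 1 there is a vertex of degree at most two within distance $R$ of $c$, and the same argument gives $|x_c|\le\eta_c$.

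Let $\varrho$ be a row from Claim~\ref{cl:rows} with first cell $c_0$. If $\varrho$ is a leaf, then walking to its first unsound cell gives $|x_{c_0}|\le\sum_{c\in\varrho}\eta_c$. Otherwise $|x_{c_0}|\le\eta_{c_0}+(|x_{c_1}|+|x_{c_2}|)/2$, where $c_1$ and $c_2$ are the children of $c_0$. By induction, every $v\in L$ satisfies
\[|x_v|\le\eta_v+\sum_\varrho2^{-{\rm age}(\varrho)}\sum_{c\in\varrho}\eta_c,\]
where $\varrho$ ranges over the tree of $v$, taken to be empty if $v$ is unsound. The squares of the coefficients sum to at most $1+\sum_{t\ge0}2^t(t+1)4^{-t}=5$. Hence
\[x_v^2\le5(2R+1)\Big(\EE_v+\sum_\varrho\sum_{c\in\varrho}\EE_c\Big).\]
We sum over $v\in L$. Each cell occurs at most once. A ball of radius $2R$ has at most $4^{2R+1}$ vertices, so each term of $\EE$ is counted at most $D$ times.
\end{proof}

\begin{claim}\label{cl:roots}
All eigenvalues of $B$ are at most three.
\end{claim}

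\begin{proof}
Let $s$ be a root. Start a walk at $s$ that moves away from $s$ by uniformly random steps, and stop it at the first vertex that has degree at most two or belongs to $L$. The walk stays in the tree from Group 1. Let $p(v)$ be the probability that it visits $v$, let $v^-$ be the parent of $v$, and let $S$ be the set of vertices where it can stop. Then
\[x_s=\sum_{v\ne s}p(v)(x_{v^-}-x_v)+\sum_{v\in S}p(v)x_v.\]
By induction from the leaves, the squared coefficients belonging to $v$ and its descendants sum to $2p(v)^2$. So all squared coefficients sum to $4\cdot2/16=1/2$. Moreover, $\sum_{v\in S\cap L}p(v)^2\le2^{-h-1}$.

Let $\EE^s$ be the part of $\EE$ within distance $h$ of $s$. The Cauchy--Schwarz inequality, with the terms $x_v$ for $v\in S\cap L$ rescaled by $2^{(1-h)/2}$, gives
\[x_s^2\le\Big(\frac12+\frac14\Big)\Big(\EE^s+2^{1-h}\sum_{v\in S\cap L}x_v^2\Big).\]
The trees of distinct roots are disjoint. By Claim~\ref{cl:leaves} and the choice of $h$, the sum of $x_s^2$ over all roots is at most $\frac34(1+2^{1-h}C)\EE\le\EE$. Therefore
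\[x^T(3I-B)x=\sum_{uv\in E(B)}(x_u-x_v)^2+\sum_v(3-\deg v)x_v^2\ge\EE-\sum_{\deg s=4}x_s^2\ge0.\qedhere\]
\end{proof}

Lemma~\ref{lm:spectral} and Claims~\ref{cl:halt} and~\ref{cl:roots} give the following, which proves the second part of Theorem~\ref{thm:alg}.

\begin{corollary}
It holds that $\pi(\HH^+)=3$ if and only if the machine does not halt.
\end{corollary}

\section{Patterns for multiplicity four}

We now prove the first part of Theorem~\ref{thm:pattern}, so let $q=4$. For $\alpha<4$, an {\em $\alpha$-configuration} is a weakly compact subset $X$ of a separable real Hilbert space such that the origin lies in the closed convex hull of $X$ and
\[A(u,v):=\alpha-\ip uv\in\{0,\ldots,4\}\qquad\mbox{for all }u,v\in X.\]
Squared distances in $X$ are integers, so $X$ is countable. The probability measures on $X$ form a weak$^*$ compact set, and their barycenters form the closed convex hull of $X$. We write $\bar x$ for the barycenter of $x$ and extend $A$ by $A(x,y)=\alpha-\ip{\bar x}{\bar y}$. Thus $A(x,x)\le\alpha$, with equality exactly when $\bar x=0$.

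\begin{lemma}\label{lm:limit}
Let $\FF$ be a non-empty family of $4$-multigraphs and let $\alpha=\pi(\FF)$. There is an $\alpha$-configuration $X$ such that the restriction of $A$ to each finite subset of $X$ is admissible.
\end{lemma}

\begin{proof}
The ratio ${\rm ex}(n,\FF)/\binom n2$ is non-increasing and large $4$-cliques contain a member of $\FF$, so $\alpha<4$. Take dense admissible multigraphs $G_n$ with $\lambda(G_n)\to\alpha$. For $m=1,2,\ldots$, list the vertices of $G_n$ given by Lemma~\ref{lm:sample} as an $m$-tuple, allowing repetitions, and concatenate the tuples into a sequence $v^n_1,v^n_2,\ldots$ Pass to a subsequence along which each $G_n(v^n_i,v^n_j)$ is eventually equal to a constant $G(i,j)$.

By Lemma~\ref{lm:dense}, the infinite matrix $\alpha J-G$ is positive semidefinite. So there are vectors $g_i$ with $\ip{g_i}{g_j}=\alpha-G(i,j)$. Let $X$ be their weak closure. The inner product is weakly continuous in each variable, so $A$ takes values in $\{0,\ldots,4\}$ on $X\times X$. The vectors of the $m$-th tuple have a convex combination of squared length at most $\alpha/m$. Hence $X$ is an $\alpha$-configuration.

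Consider a finite list of points of $X$, possibly with repetitions. Replace its members one at a time by vectors $g_i$, each so close in the weak topology that its inner products with the other current members do not change. This shows that every blow-up of a finite restriction of $A$ is contained in a blow-up of some $G_n$.
\end{proof}

It remains to show that the origin is a convex combination of finitely many points of $X$. We start with the case of small diagonal entries.

\begin{lemma}\label{lm:roots}
If an $\alpha$-configuration $X$ satisfies $A(u,u)\le2$ for all $u\in X$, then the origin is a finite convex combination of points of $X$.
\end{lemma}

\begin{proof}
For $P\in X$, the set $\{u\in X:A(u,P)=A(P,P)\}$ is weakly open in $X$ and contains $P$. By compactness, there are $P_1,\ldots,P_k\in X$ and a partition $X=X_1\cup\cdots\cup X_k$ such that $A(u,P_i)=A(P_i,P_i)$ for $u\in X_i$. Set $r_u=u-P_i$ for $u\in X_i$. Then $\|r_u\|^2=A(P_i,P_i)-A(u,u)\le2$, and all the products $\ip{r_u}{r_v}$ and $\ip{r_u}{P_j}$ are integers.

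By the Krein--Milman theorem, the set of probability measures on $X$ with barycenter zero has an extreme point $x$. Suppose that $S=\{u:x_u>0\}$ is infinite. We have
\begin{equation}\label{eq:balance}
\sum_{u\in S}x_ur_u=-\sum_{i=1}^kx(X_i)P_i.
\end{equation}
We will find a finite-dimensional space $E$ such that all but finitely many $u\in S$ lie in the support of a finitely supported $y\in\RR^S$ with $\sum_vy_vr_v\in E$. Such vectors $y$ then form an infinite-dimensional space. So some $y\ne0$ among them satisfies $\sum_vy_vr_v=0$ and has zero sum on each $X_i$. For small $\varepsilon$, both $x\pm\varepsilon y$ are probability measures with barycenter zero, a contradiction.

Join $u,v\in S$ if $\ip{r_u}{r_v}\ne0$. For a component $K$ of this graph, let $H_K$ be the closed span of the vectors $r_u$ with $u\in K$, and let $P_i^K$ be the projection of $P_i$ to $H_K$. The spaces $H_K$ are mutually orthogonal. By integrality, $\|P_i^K\|^2\ge1/2$ whenever $P_i^K\ne0$. Hence, for all but finitely many $K$, all the vectors $P_i^K$ vanish. If such a component is finite, then \eqref{eq:balance} allows us to take the restriction of $x$ to $K$ as $y$. The other finite components contain only finitely many points.

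Let $K$ be infinite. Its vectors $r_u$ form an infinite bounded set with distances at least one, so they span a space of infinite dimension. Enumerate $K$ so that all initial segments are connected. In the decomposition from Theorem~\ref{thm:witt}, a vector of squared length at most two lies in a single summand. So a connected segment of rank at least nine generates $\ZZ^m$, $A_n$ or $D_n$, and its vectors can be given integer coordinates. The first $n$ vectors need only the first $2n$ coordinates. By K\H{o}nig's lemma, we can therefore regard $H_K$ as a subspace of $\ell_2(I)$ in such a way that each $r_u$ has one or two non-zero coordinates, equal to $\pm1$. We discard the unused coordinates. The two-element supports are then the edges of a connected graph on the infinite set $I$.

The vector $P_i^K$ has integer products with all $r_u$, so all its coordinates have the same distance from $\ZZ$. It lies in $\ell_2(I)$, so this distance is zero and its support is finite. Let $T_K$ be the union of the supports of $P_1^K,\ldots,P_k^K$. Let $E$ be the sum, over infinite $K$, of the spaces of vectors in $H_K$ supported on $T_K$. Only finitely many sets $T_K$ are non-empty, so $E$ has finite dimension.

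For $u\in K$, let $r'_u$ be $r_u$ with the coordinates in $T_K$ deleted. By \eqref{eq:balance}, we have $\sum_{v\in K}x_vr'_v=0$. It suffices to show that each $r'_u$ is a finite linear combination of the vectors $r'_v$ with $v\in K\setminus\{u\}$. If this fails for $u$, then some function $\varphi:I\setminus T_K\to\RR$ satisfies $\varphi\cdot r'_u=1$ and $\varphi\cdot r'_v=0$ for all $v\ne u$. Consider the graph on $I\setminus T_K$ whose edges are the two-element supports of the $r'_v$ with $v\ne u$. The function $|\varphi|$ is constant on each of its components. Setting $\varphi$ to zero on the components disjoint from the support of $r'_u$ preserves the equations and makes $\varphi$ bounded. Since $x$ is summable, we may exchange the order of summation and obtain $0=\sum_vx_v(\varphi\cdot r'_v)=x_u$, which is impossible.
\end{proof}

\begin{proposition}\label{prop:finite}
In every $\alpha$-configuration $X$, the origin is a finite convex combination of points of $X$.
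\end{proposition}

\begin{proof}
We use induction on $\lfloor1/(4-\alpha)\rfloor$. Since $A(u,u)\le\alpha<4$, Lemma~\ref{lm:roots} allows us to assume that $A(P,P)=3$ for some $P\in X$. The set $Z=\{u\in X:A(u,P)=4\}$ is weakly compact. Every probability measure $y$ on $X\setminus Z$ satisfies
\[A(y,y)=2A(y,P)-A(P,P)-\|\bar y-P\|^2\le3.\]
If $Z$ is empty, then $\alpha=3$ and $P=0$. Otherwise, let $z$ be a probability measure on $Z$ whose barycenter has minimum length, and set $\beta=A(z,z)$.

If a measure with barycenter zero gives $Z$ mass $t$, then $4-\alpha\ge t^2(4-\beta)+(1-t)^2$. Conversely, for each $t\in[0,1]$, the right side equals $4-A(x,x)$ for $x=tz+(1-t)\delta_P$, and so it is at least $4-\alpha$. Minimizing over $t$ gives
\[\frac1{4-\alpha}=\frac1{4-\beta}+1,\]
and shows that the origin lies on the segment between $\bar z$ and $P$.

By the minimality of $\|\bar z\|$, we have $\ip u{\bar z}\ge\|\bar z\|^2$ for all $u\in Z$, with equality whenever $z_u>0$. Let $Z'\subseteq Z$ be the set where equality holds. For $u,v\in Z'$, we have $\ip{u-\bar z}{v-\bar z}=\beta-A(u,v)$. Hence $Z'-\bar z$ is a $\beta$-configuration. By induction, $\bar z$ is a finite convex combination of points of $Z'$, and the proposition follows.
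\end{proof}

Apply Proposition~\ref{prop:finite} to the configuration from Lemma~\ref{lm:limit}. The finitely many points obtained form an admissible pattern with Lagrangian $\pi(\FF)$. The empty family has the extremal pattern with the single entry $4$. This completes the proof of Theorem~\ref{thm:pattern}.

\section{Jumps for multiplicity three}

In this section $q=3$. Set $w(G)=1/(3-\lambda(G))$, and let $w$ be zero for the multigraph with no vertices. We identify sets of vertices with the multigraphs that they induce. Since $3-\lambda(G)$ is the minimum of $x^T(3J-G)x$, every partition of $G$ into sets $Y$ and $Z$ satisfies
\begin{equation}\label{eq:join}
w(G)\le w(Y)+w(Z),
\end{equation}
with equality if all pairs between $Y$ and $Z$ have multiplicity three.

\begin{lemma}\label{lm:typical}
Let $K$ be an $a$-clique in a dense $3$-multigraph $G$, where $a\le2$ and $|K|>48$. For each vertex $v$, there is a unique $b(v)\in\{1,2,3\}$ such that $G(v,k)=b(v)$ for all but at most $24$ vertices $k\in K$.
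\end{lemma}

\begin{proof}
We may assume that $v\notin K$. By Lemma~\ref{lm:dense}, there are vectors $g_u$ with $\ip{g_u}{g_{u'}}=\lambda(G)-G(u,u')$. Take a maximal collection of disjoint pairs $\{k,k'\}\subseteq K$ with $G(v,k)\ne G(v,k')$. The vectors $g_k-g_{k'}$ are orthogonal, have squared length $2a\le4$, and have non-zero integer products with $g_v$. Since $\|g_v\|^2\le3$, Bessel's inequality shows that there are at most twelve pairs.
\end{proof}

We say that $k\in K$ is {\em exceptional} for $v$ if $G(v,k)\ne b(v)$. The next two lemmas describe dense multigraphs with and without a large $2$-clique.

\begin{lemma}\label{lm:two}
There is a constant $N_0>48$ such that, if $K$ is a $2$-clique of size at least $N_0$ in a dense $3$-multigraph $G$, then $Y=\{v:b(v)\le2\}$ satisfies $w(Y)\le1$.
\end{lemma}

\begin{proof}
Set $\Gamma(u,v)=b(u)+b(v)-2-G(u,v)$ for $u,v\in Y$. Let $y$ be a vector supported on at most $m_0$ vertices of $Y$, and let $\sigma$ be its sum. Choose $n=|K|-24m_0$ vertices of $K$ that are exceptional for none of these vertices, and give each of them the value $-\sigma/n$. Applying Lemma~\ref{lm:dense} to the extended vector gives $y^T\Gamma y\ge-2\sigma^2/n$. There are only finitely many possible principal submatrices of $\Gamma$ of order at most $m_0$. So all those that occur are positive semidefinite if $N_0$ is large enough.

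If $b(u)=1$, then $\Gamma(u,u)=0$, and so the whole row of $u$ is zero. The rest of $\Gamma$ has diagonal entries $2$ and other entries in $\{-1,0,1\}$, because $G$ is complete. By Theorem~\ref{thm:vij}, $\Gamma$ is positive semidefinite. Hence every probability vector $y$ on $Y$ satisfies $y^TGy=2\sum_vb(v)y_v-2-y^T\Gamma y\le2$.
\end{proof}

\begin{lemma}\label{lm:one}
For every $N$, one can compute $N'$ such that every dense $3$-multigraph $G$ with no $2$-clique and no $3$-clique of size $N$ is a blow-up of a pattern with at most $N'$ vertices.
\end{lemma}

\begin{proof}
Call two vertices {\em twins} if exchanging them is an automorphism. This is an equivalence relation, and it suffices to bound the number of its classes. By Ramsey's theorem, there is $N_1\ge2$ such that any $N_1$ vertices of $G$ include a pair of multiplicity one. If the number of classes exceeds a further Ramsey number $N'$, then $G$ has a $1$-clique $K$ of size $98N_1+1$ that contains no twins.

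Two vertices of $K$ that are exceptional for no vertex outside $K$ would be twins. So for all but at most one $k\in K$, we can choose $v_k\notin K$ with $\delta_k=G(v_k,k)-b(v_k)\ne0$. Draw an arc from $k$ to every other vertex that is exceptional for $v_k$. All out-degrees are at most $24$, so $2N_1$ of these vertices $k$ span no arc. Their vertices $v_k$ are distinct, and $N_1$ of them have $\delta_k$ of the same sign $\varepsilon$. Among those, choose $k$ and $l$ with $G(v_k,v_l)=1$. The vector $y=e_k-e_l+\varepsilon(e_{v_k}-e_{v_l})$ satisfies
\[y^TGy=-4+2\varepsilon(\delta_k+\delta_l)\ge0,\]
which contradicts Lemma~\ref{lm:dense}.
\end{proof}

\begin{proposition}\label{prop:gap}
For every real $s$, there is $c(s)>0$ such that no $3$-multigraph $G$ satisfies $s<w(G)<s+c(s)$. If $s$ is rational, then a rational $c(s)$ can be computed from $s$.
\end{proposition}

\begin{proof}
Every value of $w$ is zero or at least $1/3$, which settles $s<1/3$. Let $s\ge1/3$, and assume by induction that $c'=c(s-1)$ has been found. Choose integers $m$ and $N$ with
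\[\frac{3(s+1)^2+2}m\le\frac{c'}2\qquad\mbox{and}\qquad N\ge\max\{N_0,\,25m,\,3(s+1)\}.\]
It suffices to consider dense $G$ with $s<w(G)<s+1$. A $3$-clique of size $N$ has $w=N/3$, so $G$ has no such clique.

Suppose that $G$ has a $2$-clique $K$ of size $N$, and let $Z=\{v:b(v)=3\}$. By \eqref{eq:join} and Lemma~\ref{lm:two}, we have $w(Z)>s-1$, and so $w(Z)\ge s-1+c'$. Lemma~\ref{lm:sample} gives $Z'\subseteq Z$ with at most $m$ vertices and $w(Z')\ge w(Z)-3(s+1)^2/m$. Let $K'$ consist of $m$ vertices of $K$ that are exceptional for no vertex of $Z'$. Then $w(K')=1/(1+2/m)\ge1-2/m$, and the case of equality in \eqref{eq:join} yields
\[w(G)\ge w(Z')+w(K')\ge s+c'/2.\]

Otherwise, by Lemma~\ref{lm:one}, $G$ is a blow-up of one of finitely many patterns, which we can list. Fix one of them. Consider its blow-ups in which some classes have prescribed sizes and the others are free. We find a gap above $s$ for these blow-ups by induction on the number of free classes. The supremum of their Lagrangians is the Lagrangian of the pattern obtained by expanding the prescribed classes into single vertices, so it can be computed. If it is at most $3-1/s$, then there is nothing to prove. Otherwise, find $t$ such that the blow-up $G_t$ with all free classes of size $t$ satisfies $w(G_t)>s$. Any other blow-up either contains $G_t$ or has a free class of size less than $t$. The latter possibility leaves finitely many cases with fewer free classes.

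We let $c(s)$ be the minimum of $1$, $c'/2$ and the gaps found for the patterns.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:jump}]
Suppose that $\pi_1>\pi_2>\cdots$ are Tur\'an densities, and let $\alpha<3$ be their limit. By Lemma~\ref{lm:sup}, there are multigraphs $G_i$ with $\pi_{i+1}<\lambda(G_i)\le\pi_i$. This contradicts Proposition~\ref{prop:gap} for $s=1/(3-\alpha)$.
\end{proof}

\begin{proof}[Proof of the first part of Theorem~\ref{thm:alg}]
Let $\FF$ be a non-empty finite family of $3$-multigraphs, so that $\pi(\FF)<3$. Admissibility of a pattern can be tested on a single sufficiently large blow-up. Search for an admissible pattern $A$ and an integer $n\ge2$ such that
\[{\rm ex}(n,\FF)\Big/\binom n2<3-\frac1{s+c(s)},\qquad\mbox{where }s=\frac1{3-\lambda(A)}.\]
The search ends because $\FF$ has an extremal pattern by Theorem~\ref{thm:pattern}. The left side is at least $\pi(\FF)$. So by Proposition~\ref{prop:gap}, no admissible multigraph has a Lagrangian larger than $\lambda(A)$, and Lemma~\ref{lm:sup} gives $\pi(\FF)=\lambda(A)$.
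\end{proof}

\section{Conclusion}

Multiplicity four is the only one at which the answers to Conjecture~\ref{conj:pattern} and Problem~\ref{prob:alg} differ. Every finite family of $4$-multigraphs has an extremal pattern, but no computable function of the family bounds the size of the smallest one. Indeed, such a bound would allow us to compute the density.

Theorem~\ref{thm:jump} implies that every family $\FF$ of $3$-multigraphs has a finite subfamily with the same density. If $\FF_n$ consists of the members with at most $n$ vertices, then $\pi(\FF)\le\pi(\FF_n)\le{\rm ex}(n,\FF)/\binom n2$, and the non-increasing sequence $\pi(\FF_n)$ must be eventually constant.

The negative results carry over to digraphs with at most $p$ parallel arcs in each direction. Forbidding all orientations of the members of a family of $2p$-multigraphs gives a digraph problem with the same extremal function. Hence the algorithm of~\cite{BES85} for $p=1$ has no extension to $p=2$, and irrational densities occur for $p=3$.

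We leave two questions open. We do not know whether a finite family of multigraphs can have transcendental density; by Theorem~\ref{thm:pattern}, this would require $q\ge5$. We also do not know whether the negative parts of Theorems~\ref{thm:pattern} and~\ref{thm:alg} have analogues for a single forbidden multigraph.

\end{document}
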